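\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{uthm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{udef}{Definition}

\newcommand{\goal}[1]{\par\medskip\noindent{\it #1}\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\D}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title[The David--Semmes problem in infinite codimension]{Bounded Riesz transforms and uniform rectifiability: the case of infinite codimension}
\author{Claude}
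\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $s$-dimensional Ahlfors--David regular measure in a Hilbert space, or in any superreflexive Banach space, can have a bounded Riesz transform only if $s$ is an integer and the measure satisfies the bilateral weak geometric lemma. It is then uniformly rectifiable. The constants do not depend on the dimension of the ambient space. The Riesz kernel may be multiplied by any positive even Lipschitz function of the direction that is bounded away from zero. In $c_0$ the statement is false.
\end{abstract}

\maketitle

\section{Introduction}

David and Semmes \cite{DS1,DS2} showed that an $n$-dimensional Ahlfors--David regular (AD regular) measure $\mu$ in $\R^d$ is uniformly rectifiable exactly when all smooth odd $n$-dimensional singular integrals are bounded in $L^2(\mu)$. They asked whether the Riesz kernel $x/|x|^{n+1}$ alone would do. Mattila, Melnikov, and Verdera \cite{MMV} answered this for $n=1$ by means of Menger curvature. Nazarov, Tolsa, and Volberg \cite{NTV} did so for $n=d-1$ by means of the maximum principle for harmonic functions, and named that principle as the obstacle in other codimensions. The range $2\le n\le d-2$, still listed as open in the survey \cite{T}, is the subject of a recent preprint of OpenAI \cite{O}, which gives a positive answer there too.

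These are theorems about one kernel in a finite-dimensional Euclidean space. The question, however, makes sense in every normed space, and its geometric side has already left $\R^d$. The traveling salesman theorem holds in Hilbert space \cite{S}, and uniform rectifiability has been developed in general metric spaces \cite{BHS}. So one may ask what the link between the Riesz transform and rectifiability really depends on. We shall see that finite dimension, the inner product, and the differential equation satisfied by the kernel are all dispensable. It is enough that the space has a uniformly convex renorming and that the kernel is a repulsive central force.

\begin{uthm}
Let $X$ be a superreflexive real Banach space and let $\mu$ be an AD regular measure of dimension $s>0$ in $X$. Let
$$
K(x)=\frac{x}{|x|^{s+1}}\,,\quad\text{or, more generally,}\quad K(x)=\kappa(x)\,x\,,
$$
where $\kappa$ is even, homogeneous of degree $-s-1$, and, on the unit sphere, Lipschitz and bounded below by a positive constant. If the operator $f\mapsto K*(f\mu)$ is bounded from $L^2(\mu)$ to $L^2(\mu;X)$, then $s$ is an integer and $\mu$ satisfies the bilateral weak geometric lemma. The constants depend on $X$ only through its martingale cotype exponent and constant.
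\end{uthm}

The bilateral weak geometric lemma says that, outside a Carleson set of balls, the support of $\mu$ is close to an $s$-plane and that plane is close to the support. Bate, Hyde, and Schul \cite{BHS}, extending a theorem of \cite{DS2}, proved the following. Let $E$ be a complete AD regular metric space of dimension $n$. Suppose that for every $\gamma>0$, all balls $B(x,r)$ of $E$ outside a Carleson set are $\gamma r$-close, in the Gromov--Hausdorff sense, to balls of radius $r$ in $n$-dimensional normed spaces. Then $E$ is uniformly rectifiable. That is, a fixed portion of each ball of radius $r$ is the image of a subset of a Euclidean $n$-ball of radius $r$ under a map with a fixed Lipschitz bound. Hence \emph{the measure in the theorem is uniformly rectifiable}.

The theorem applies to Hilbert space, to $L^p$ with $1<p<\infty$, and to $\R^d$ with an arbitrary norm. For the Euclidean Riesz transform it gives bounds independent of $d$. For general $\kappa$ it appears to be new already for $n=d-1\ge2$, since such kernels have no harmonicity. Some assumption on $X$ is necessary: in $c_0$ there are Cantor sets of every dimension on which the Riesz transform is bounded.

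The proof rests on two facts about limiting measures whose Riesz transform is constant on the support. On such a measure every linear functional is a harmonic function for the nonlocal Dirichlet form with kernel $\kappa(x-y)$.

The first fact (Proposition \ref{finite}) is that the Lipschitz harmonic functions form a space of bounded finite dimension. Thus the limiting measure lies in a finite-dimensional subspace, whatever Banach space we started from. This is the step that removes the ambient dimension. Without it, the usual way of finding flat pieces, which lowers the dimension of the span by one at a time, would never end.

The second fact (Proposition \ref{improve}) is that once such a measure is flat enough at one scale, it is flatter at the next. Flatness is therefore inherited by smaller balls until the Riesz transform oscillates, and a counting argument finishes the proof.

The main limitation is that the lower regularity of $\mu$ is used throughout. We do not settle the David--Semmes problem for arbitrary sets of finite measure in intermediate codimensions. Nor do we decide what happens in spaces such as $L^1$, which are not superreflexive but contain no copy of $c_0$.

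\section{Acknowledgements}

Several ideas used below belong to others. Testing the Riesz transform against mean zero Lipschitz functions, and the flatness of limiting measures carried by a plane, come from \cite{NTV} and from the theory of reflectionless measures of Jaye and Nazarov \cite{JN}, where Wiener's lemma is also used. The touching argument goes back to Mattila and Preiss \cite{MP} and Vihtil\"a \cite{V}; see also \cite{NTV}. The dimension count adapts to a nonlocal operator the method of Colding and Minicozzi \cite{CM} and Kleiner \cite{K}. Improvement of flatness by compactness is De Giorgi's scheme, and its version with tails was used for nonlocal minimal surfaces in \cite{CRS}. The nonlocal energy of the normal coordinates of a reflectionless measure also appears in \cite{CLL}.

We use nothing from \cite{O} and have not compared the two proofs. We claim no priority for the finite-dimensional Euclidean Riesz transform, apart from the independence of $d$, or for any step the two arguments may share.

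\section{The structure of the paper}

Sections \ref{form} and \ref{rare} define the oscillation of the Riesz transform and show that it is small on most balls. Superreflexivity and the operator bound are used only there. Section \ref{limits} explains how to pass to limits when the ambient space varies. Sections \ref{energy}--\ref{improvement} study the limiting measures, and Sections \ref{back} and \ref{counting} deduce the theorem. The last section contains the example in $c_0$. The reader is expected to know elementary Calder\'on--Zygmund theory. The other quoted results are stated where they are needed.

\section{The notation}

The norm of a Banach space is denoted by $|\cdot|$, and $B(x,r)$ is an open ball. We fix $s>0$ and $C_0\ge1$.

\begin{udef}
A \emph{system} is a triple $(X,\kappa,\mu)$ with the following properties.
\begin{itemize}
\item $X$ is a real Banach space.
\item $\kappa(\lambda x)=|\lambda|^{-s-1}\kappa(x)$ for $x\neq0$ and real $\lambda\ne0$. On the unit sphere, $\kappa$ is $C_0$-Lipschitz and $C_0^{-1}\le\kappa\le C_0$.
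\item $\mu$ is a non-zero Radon measure with closed support $E$. For $x\in E$ we have $\mu(B(x,r))\le C_0r^s$ for all $r>0$, and $\mu(B(x,r))\ge C_0^{-1}r^s$ for $0<r\le\diam E$.
\end{itemize}
The system is \emph{unbounded} if $E$ is.
\end{udef}

Constants $c,C$ depend only on $s$ and $C_0$ unless we say otherwise. A $\delta r$-separated subset of $E\cap B(x,r)$, $0<\delta\le1$, has at most $C\delta^{-s}$ points, so closed bounded subsets of $E$ are compact. We will use freely the estimates
$$
|\kappa(x)-\kappa(x')|\le\frac{C|x-x'|}{\min(|x|,|x'|)^{s+2}}
$$
and, for $x\in E$ and $a>0$,
$$
\int_{B(x,r)}|x-y|^{1-s}\,d\mu(y)\le Cr\,,\qquad
\int_{X\setminus B(x,r)}\frac{d\mu(y)}{|x-y|^{s+a}}\le \frac{C(a)}{r^{a}}\,.
$$
For $x\in E$, the rescaled measure $\mu_{x,r}=r^{-s}\mu(x+r\,\cdot)$ gives a system again.

Put $\kappa_t=\min(\kappa,t^{-s-1})$, with $\kappa_t(0)=t^{-s-1}$. This Lipschitz function equals $\kappa$ for $|x|\ge Ct$. The hypothesis of the theorem means that the operators
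$$
R_tf(x)=\int\kappa_t(x-y)\,(x-y)f(y)\,d\mu(y)
$$
are bounded from $L^2(\mu)$ to $L^2(\mu;X)$ uniformly in $t>0$. Sharp truncations give the same notion, because the difference is dominated by the maximal function.

Our standard cutoff is
$$
\eta_{x,r}(y)=\min\bigl(1,\max(0,2-|y-x|/r)\bigr)\,.
$$
It equals $1$ on $B(x,r)$ and vanishes outside $B(x,2r)$.

When $s=n$ is an integer, a \emph{plane} is an $n$-dimensional affine subspace. For $x\in E$, put
$$
b\beta(x,r)=\frac1r\inf_L\Bigl[\sup_{y\in E\cap B(x,r)}\dist(y,L)+\sup_{y\in L\cap B(x,r)}\dist(y,E)\Bigr],
$$
where $L$ runs over the planes meeting $B(x,r)$. The \emph{bilateral weak geometric lemma} is the assertion that for every $\gamma>0$,
\begin{equation}\label{bwgl}
\int_0^{r_0}\mu\{x\in E\cap B(x_0,r_0):b\beta(x,r)>\gamma\}\,\frac{dr}r\le C(\gamma)\,r_0^n
\end{equation}
for all $x_0\in E$ and $0<r_0\le\diam E$.

We will mostly measure flatness by the \emph{excess}
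$$
\ex(x,r)=\inf_L\,\sup_{R\ge r}\Bigl(\frac rR\Bigr)^{1/4}e(x,R,L)\,,
$$
where the infimum is over all planes and
$$
e(x,R,L)^2=R^{-n-2}\int\dist(y,L)^2\,\eta_{x,R}(y)\,d\mu(y)\,.
$$
Since $\eta_{y,R}\le\eta_{z,3R}$ when $|y-z|\le R$, we have
\begin{equation}\label{shift}
\ex(y,r)\le C(r/r_0)^{1/4}\ex(z,r_0)\qquad\text{if } r\ge r_0,\ |y-z|\le r\,.
\end{equation}

\section{The Riesz transform as a nonlocal Laplacian}\label{form}

\goal{Here we define the pairing of $K*\mu$ with a mean zero function and view it as a Dirichlet form evaluated at the identity map.}

A \emph{test function} is a real Lipschitz function $\f$ on $E$ with bounded support and $\int\f\,d\mu=0$. Suppose that $\f$ vanishes outside $B(z,r)$, where $z\in E$. Then $|\f|\le2r\|\f\|_{\Lip}$. For a Lipschitz function $f$ on $E$ with values in $\R$ or $X$, and for $R\ge2r$, put
$$
\EE_{t,R}(f,\f)=\iint\f(x)\,(f(x)-f(y))\,\kappa_t(x-y)\,\eta_{z,R}(y)\,d\mu(x)\,d\mu(y)\,.
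$$
Let $B$ be any ball containing $B(z,2r)$. Symmetrizing the integral over $B\times B$, we see that as $t\to0$ and $R\to\infty$ this quantity tends to
\begin{multline}\label{defE}
\EE(f,\f)=\frac12\iint_{B\times B}(f(x)-f(y))(\f(x)-\f(y))\,\kappa(x-y)\,d\mu(x)\,d\mu(y)\\
+\int_{E\setminus B}\Bigl[\int\f(x)(f(x)-f(y))\,\kappa(x-y)\,d\mu(x)\Bigr]d\mu(y)\,.
\end{multline}
Indeed, the first integrand is at most $C\|f\|_{\Lip}\|\f\|_{\Lip}|x-y|^{1-s}$. Since $\f$ has mean zero, the bracket is at most $C\|f\|_{\Lip}\|\f\|_{\Lip}r^{s+2}|y-z|^{-s-1}$. The same bounds give, for $t\le cr$,
\begin{equation}\label{rate}
|\EE(f,\f)-\EE_{t,R}(f,\f)|\le C\|f\|_{\Lip}\|\f\|_{\Lip}\bigl(tr^s+r^{s+2}R^{-1}\bigr)\,.
\end{equation}
The value of \eqref{defE} does not depend on $B$, and hence not on $z$ or $r$.

The vector $\EE(\id,\f)\in X$ plays the role of $\int(K*\mu)\f\,d\mu$. For $x\in E$, define
$$
\osc(x,r)=r^{-s}\sup_\f|\EE(\id,\f)|\,,
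$$
where $\f$ runs over the test functions that vanish outside $B(x,r)$ and have $\|\f\|_{\Lip}\le1/r$. This quantity is invariant under rescaling, and
\begin{equation}\label{oscmon}
\osc(x,r')\le(r/r')^{s+1}\osc(x,r)\qquad\text{for }r'\le r\,.
\end{equation}

\begin{udef}
In an unbounded system, a Lipschitz function $h:E\to\R$ is \emph{harmonic} if $\EE(h,\f)=0$ for all test functions $\f$. A system is \emph{reflectionless} if it is unbounded and $\EE(\id,\f)=0$ for all test functions $\f$.
\end{udef}

In a reflectionless system, the restriction to $E$ of every continuous affine function is harmonic.

\section{Large oscillations are rare}\label{rare}

\goal{We now show that, under the assumptions of the theorem, the oscillations satisfy a Carleson condition.}

We need two known results. The first is Pisier's theorem \cite{P}. If $X$ is superreflexive, then there are $q\in[2,\infty)$ and $M$ such that every $X$-valued martingale satisfies
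\begin{equation}\label{cotype}
\sum_k\|f_{k+1}-f_k\|_{L^q}^q\le M^q\sup_k\|f_k\|_{L^q}^q\,.
\end{equation}
These $q$ and $M$ are the martingale cotype exponent and constant. In Hilbert space, $q=2$ and $M=1$.

The second is the construction of adjacent lattices by Hyt\"onen and Kairema \cite{HK}. For each sufficiently small $\theta>0$, there are finitely many lattices on $E$ with the following properties. Each lattice is a sequence $\D_k$, $k\in\mathbb Z$, of successively finer Borel partitions of $E$. A cell $Q\in\D_k$ has a center $z_Q\in Q$ and a size $\ell(Q)$, which is a fixed multiple of $\theta^k$, and
$$
E\cap B(z_Q,c_1\ell(Q))\subset Q\subset B(z_Q,\ell(Q))\,.
$$
Every set $E\cap B(x,r)$, $x\in E$, lies in a cell of size comparable to $r$ from one of the lattices. The number of lattices and all constants depend only on $\theta,s,C_0$.

We single out one lattice $\D$. Sums over $Q\subset P$ run over all descendants of $P$ in $\D$, including $P$, and cells of different generations count as different.

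\begin{lem}\label{carleson}
Under the assumptions of the theorem, for every $A\ge1$ and every $P\in\D$ with $\ell(P)\le\diam E$,
$$
\sum_{Q\subset P}\osc(z_Q,A\ell(Q))^q\,\mu(Q)\le C\mu(P)\,.
$$
Here $C$ also depends on $A,\theta,q,M$, and the operator norm.
\end{lem}

\begin{proof}
The kernels of $R_t$ satisfy the standard size and smoothness estimates uniformly in $t$. By Calder\'on--Zygmund theory, which applies to vector valued kernels, the operators $R_t$ are uniformly bounded from $L^q(\mu)$ to $L^q(\mu;X)$. Hence the Lipschitz functions $f_t=R_t\eta_{z_P,4A\ell(P)}$ satisfy $\int|f_t|^q\,d\mu\le C\mu(P)$.

Let $Q\subset P$ and $r=A\ell(Q)$. Put $o_t(Q)=r^{-s}\sup_\f|\int\f f_t\,d\mu|$, with $\f$ as in the definition of $\osc(z_Q,r)$. Using \eqref{defE} with $B=B(z_P,4A\ell(P))$ and the bound for the bracket, we get
$$
\osc(z_Q,r)\le\liminf_{t\to0}o_t(Q)+C\ell(Q)/\ell(P)\,.
$$
The last term contributes a geometric series. By Fatou's lemma, it remains to bound $\sum_Qo_t(Q)^q\mu(Q)$ uniformly in $t$.

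Choose a cell $\widehat Q\supset E\cap B(z_Q,r)$ of size comparable to $r$ in one of the lattices, and let $k$ be its generation. Let $\mathbb E_j$ be the conditional expectations of that lattice, and put $d_j=\mathbb E_{j+1}f_t-\mathbb E_jf_t$. Since $\f$ is carried by $\widehat Q$ and has mean zero,
$$
\int\f f_t\,d\mu=\sum_{j\ge0}\int_{\widehat Q}(\f-\mathbb E_{k+j}\f)\,d_{k+j}\,d\mu\,.
$$
We have $|\f-\mathbb E_{k+j}\f|\le C\theta^j$, so H\"older's inequality gives
$$
o_t(Q)^q\mu(Q)\le C\sum_{j\ge0}\theta^j\int_{\widehat Q}|d_{k+j}|^q\,d\mu\,.
$$
Each $\widehat Q$ serves boundedly many $Q$. Sum over $Q$ and apply \eqref{cotype} in each lattice.
\end{proof}

\section{Limits of systems}\label{limits}

\goal{Measures in infinite-dimensional spaces need not have weakly convergent subsequences. In this section we recover compactness by letting the space change in the limit.}

Let $(X_j,\kappa_j,\mu_j)$ be systems with $0\in E_j$ and $\diam E_j\to\infty$ (infinite diameters are allowed). Fix a non-principal ultrafilter $\U$ on $\mathbb N$. Limits in $j$ are taken along $\U$, and ``for most $j$'' means for all $j$ in a set from $\U$.

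The ultraproduct $X$ is the space of bounded sequences $x=(x_j)$, $x_j\in X_j$, with the norm $|x|=\lim|x_j|$, modulo the sequences of norm zero. It is a Banach space, and we call $x$ the limit of the $x_j$. Put $\kappa(x)=\lim\kappa_j(x_j)$ for $x\ne0$. Let $E$ be the set of limits of bounded sequences $x_j\in E_j$. Then $\dist(x,E)=\lim\dist(x_j,E_j)$ for all $x\in X$, and $E$ is closed. Its closed bounded subsets are compact, because $E_j\cap B(0,R)$ has a $\delta$-net whose cardinality is bounded independently of $j$.

Call a sequence of real functions $f_j$ on $X_j$ (or on $X_j\times X_j$) \emph{tame} if they are uniformly Lipschitz and vanish outside a ball of fixed radius about the origin. Its limit is the function $f(x)=\lim f_j(x_j)$.

\begin{lem}\label{limit}
There is a measure $\mu$ with support $E$ such that $(X,\kappa,\mu)$ is an unbounded system and the following hold.
\begin{enumerate}
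\item For tame sequences, $\int f\,d\mu=\lim\int f_j\,d\mu_j$, and likewise for double integrals.
\item If $\osc_j(0,R)\to0$ for every $R$, then the limit is reflectionless.
\item If $s$ is an integer and $x$ is the limit of $x_j\in E_j$, then $\ex(x,r)=\lim\ex_j(x_j,r)$ for every $r>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a tame sequence we have $\sup_Ef=\lim\sup_{E_j}f_j$, where the right side is the limit of the suprema. Hence $\lim\int f_j\,d\mu_j$ is a positive linear functional of $f|_E$. It is bounded by $C_0R^s\sup_E|f|$ if the $f_j$ vanish outside $B(0,R)$. The limits of tame sequences form an algebra that separates points and contains the cutoffs $\eta_{0,R}$. The Stone--Weierstrass and Riesz representation theorems now give $\mu$.

Testing on radial bumps shows that $\mu$ satisfies both regularity bounds at all points of $E$ and for all radii. In particular, $E$ is unbounded. The limit of a tame sequence of functions of two variables is uniformly approximated on $E\times E$ by sums of products of limits of tame sequences, with supports in a fixed ball. The same approximation holds on $E_j\times E_j$ for most $j$. This proves (1).

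To prove (2), first let $\f$ be the limit of a tame sequence of test functions $\f_j$. Represent the vector $v=\EE(\id,\f)$ by a sequence $(v_j)$, and choose norm one functionals $h_j$ with $h_j(v_j)=|v_j|$. Their limit $h$ is a functional on $X$ with $h(v)=|v|$. By (1) and \eqref{rate},
$$
|v|=\EE(h,\f)=\lim\EE_j(h_j,\f_j)=0\,.
$$
Now let $\f$ be any test function, vanishing outside $B(0,r)$, say. For a finite net $\{x^i\}$ in $E\cap B(0,2r)$, put
$$
\psi(x)=\eta_{0,r}(x)\Bigl[\min_i\bigl(\f(x^i)+\|\f\|_{\Lip}|x-x^i|\bigr)-a\Bigr],
$$
where $a$ is chosen so that $\int\psi\,d\mu=0$. The same formula in $X_j$, with constants $a_j\to a$, exhibits $\psi$ as the limit of a tame sequence of test functions. As the net gets finer, $\psi\to\f$ uniformly on $E$ with bounded Lipschitz norms. So \eqref{rate} gives $\EE(\id,\f)=0$.

For (3), let $L_j\subset X_j$ be planes at bounded distance from the origin. Their direction spaces have Auerbach bases, that is, bases of unit vectors $e^i_j$ with $|\sum_it_ie_j^i|\ge\max_i|t_i|$. The limit vectors satisfy the same inequality. Thus the limits of points of $L_j$ form a plane $L$, and $\dist(y,L)=\lim\dist(y_j,L_j)$. Every plane in $X$ arises in this way. By (1), $e(x,R,L)=\lim e_j(x_j,R,L_j)$. This convergence is uniform for $R$ in compact subsets of $(0,\infty)$, by equicontinuity.

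In any system, planes through $x$ show that $\ex(x,r)\le C$. In our systems, for most $j$, lower regularity then lets us restrict the infimum to planes with $\dist(x,L)\le Cr$. For these planes $e(x,R,L)\le C$ for all $R\ge r$, so the radii $R>Tr$ change the supremum by at most $CT^{-1/4}$. This proves (3).
\end{proof}

If all $X_j$ are one finite-dimensional vector space and the norms converge to a norm, then $X$ is that space with the limit norm, and $\mu$ is an ordinary weak limit.

\section{The energy estimate}\label{energy}

\goal{Next we prove a Caccioppoli inequality for harmonic functions. Its tail is light enough to allow faster than linear growth.}

Consider an unbounded system with $0\in E$, and write $B_r=B(0,r)$. Define the quadratic forms
$$
V_r(h)=\min_{a\in\R}\int_{B_r}|h-a|^2\,d\mu\,,\qquad W_r(h)=\sum_{j\ge0}2^{-j(s+3)}V_{2^jr}(h)\,.
$$
Directly from the definitions,
\begin{equation}\label{W}
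W_r=V_r+2^{-s-3}W_{2r}\,,\qquad W_r\le W_{2r}\,,\qquad W_r(h)\le Cr^{s+2}\|h\|_{\Lip}^2\,.
\end{equation}

\begin{lem}\label{cacc}
Every harmonic function $h$ satisfies
$$
\iint_{B_r\times B_r}|h(x)-h(y)|^2\kappa(x-y)\,d\mu(x)\,d\mu(y)\le \frac Cr\,W_r(h)\,.
$$
\end{lem}

\begin{proof}
Rescale so that $r=1$, and put $\eta=\eta_{0,1}$. Subtracting a constant from $h$, we may assume that $\f=\eta^2h$ has mean zero. Let
$$
a_j^2=2^{-js}\int_{B_{2^j}}h^2\,d\mu\,,\qquad v_j^2=2^{-js}V_{2^j}(h)\,.
$$
The mean of $h$ over $B_2$ is at most $Cv_1$ in absolute value, because $\int\eta^2h\,d\mu=0$. The means over $B_{2^{j-1}}$ and $B_{2^j}$ differ by at most $Cv_j$. Hence $a_j\le C(v_1+\dots+v_j)$ for $j\ge1$, and Young's convolution inequality gives
\begin{equation}\label{aj}
\sum_{j\ge1}2^{-3j}a_j^2\le C\sum_{j\ge1}2^{-3j}v_j^2\le CW_1(h)\,.
\end{equation}

Write out the equation $\EE(h,\f)=0$ using \eqref{defE} with $B=B_4$. We have
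\begin{multline*}
(h(x)-h(y))(\f(x)-\f(y))\\=\bigl((\eta h)(x)-(\eta h)(y)\bigr)^2-h(x)h(y)(\eta(x)-\eta(y))^2\,.
\end{multline*}
The integral of the first term on the right dominates the quantity we want to estimate. The integral of the second is at most $Ca_2^2$ in absolute value, since $\int_{B_4}(\eta(x)-\eta(y))^2\kappa(x-y)\,d\mu(y)\le C$ for $x\in E\cap B_4$.

For $|y|\ge4$, the mean zero property of $\f$ bounds the bracket in \eqref{defE} by
$$
Ca_1^2|y|^{-s-1}+Ca_1|h(y)|\,|y|^{-s-2}\,.
$$
The integral of this over $E\setminus B_4$ is at most $Ca_1^2+Ca_1\sum_{j\ge1}2^{-2j}a_j$. By the Cauchy--Schwarz inequality and \eqref{aj}, all these terms are bounded by $CW_1(h)$.
\end{proof}

\section{Reflectionless measures are finite-dimensional}

\goal{In this section the ambient space disappears from the problem.}

\begin{prop}\label{finite}
There is $D=D(s,C_0)$ such that, in any unbounded system with $0\in E$, the harmonic functions vanishing at $0$ form a space of dimension at most $D$. Consequently, the support of a reflectionless system lies in an affine subspace of dimension at most $D$.
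\end{prop}

\begin{proof}
Let $\mathcal H$ be a space of such functions of finite dimension $m$. Each $W_r$ is a positive definite quadratic form on $\mathcal H$.

Fix $\delta\in(0,1)$. Cover $E\cap B_r$ by the balls $B^i$ of radius $\delta r$ centered at the points of a maximal $\delta r$-separated subset. There are at most $N=C\delta^{-s}$ of them. They lie in $B_{2r}$ and have bounded overlap on $E$. Suppose that $h\in\mathcal H$ has mean zero on every $B^i$. Then
\begin{align*}
\int_{B^i}h^2\,d\mu&=\frac1{2\mu(B^i)}\iint_{B^i\times B^i}|h(x)-h(y)|^2\,d\mu\,d\mu\\
&\le C\delta r\iint_{B^i\times B^i}|h(x)-h(y)|^2\kappa(x-y)\,d\mu\,d\mu\,.
\end{align*}
Summing over $i$ and using Lemma \ref{cacc} and \eqref{W}, we get
$$
V_r(h)\le C\delta\,W_{2r}(h)\le C\delta\,W_r(h)\,.
$$
Choose $\delta=\delta(s,C_0)$ so that the last factor $C\delta$ is at most $\frac14$. The identity in \eqref{W} then gives
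$$
W_{2r}(h)\ge\lambda W_r(h)\,,\qquad\text{where }\lambda=\tfrac32\cdot2^{s+2}\,.
$$
This holds on a subspace of $\mathcal H$ of codimension at most $N$, while $W_{2r}\ge W_r$ on all of $\mathcal H$. By the minimax principle, in any fixed basis of $\mathcal H$,
$$
\det W_{2r}\ge\lambda^{m-N}\det W_r\qquad\text{for every }r>0\,.
$$
On the other hand, $\det W_r\le C(\mathcal H)\,r^{(s+2)m}$ by \eqref{W}. Taking $r=2^k$ and letting $k\to\infty$, we obtain $\lambda^{m-N}\le2^{(s+2)m}$. Thus $(3/2)^m\le\lambda^N$, which bounds $m$.

In a reflectionless system with $0\in E$, the restrictions of continuous linear functionals to $E$ are harmonic. If $E$ contains $m$ linearly independent vectors, the Hahn--Banach theorem provides $m$ linearly independent restrictions. So $m\le D$.
\end{proof}

\section{Touching the support}

\goal{We show that a reflectionless measure has integer dimension and is very flat somewhere in every ball.}

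\begin{lem}\label{touch}
Let the support $E$ of a reflectionless system lie in a finite-dimensional linear subspace $Y$, and let $w\in Y\setminus E$. Let $z$ be a point of $E$ nearest to $w$ with respect to some Euclidean structure on $Y$. Then the limit of the measures $\mu_{z,1/j}$ is reflectionless and is supported in a hyperplane of $Y$.
\end{lem}

\begin{proof}
We may assume that $X=Y$ and $z=0$. We first claim that
\begin{equation}\label{annuli}
\Bigl|\int_{r\le|y|<1}K(y)\,d\mu(y)\Bigr|\le C\qquad\text{for }0<r<1\,.
\end{equation}
For $0<r\le1$, let $\psi_r=\eta_{0,r}/\int\eta_{0,r}\,d\mu$. For $R\ge4$, put
$$
I_r=\lim_{t\to0}\iint\psi_r(x)\,\kappa_t(x-y)(x-y)\,\eta_{0,R}(y)\,d\mu(x)\,d\mu(y)\,.
$$
The part with $|y|<4r$ is bounded by a constant, as one sees by symmetrizing and using $\|\psi_r\|_{\Lip}\le Cr^{-s-1}$. For $|y|\ge4r$ and $|x|\le2r$, we have $|K(x-y)+K(y)|\le Cr|y|^{-s-1}$. Hence
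$$
\Bigl|I_r+\int_{|y|\ge r}K(y)\,\eta_{0,R}(y)\,d\mu(y)\Bigr|\le C\,.
$$
As $R\to\infty$, the difference $I_r-I_1$ tends to $\EE(\id,\psi_r-\psi_1)=0$. This proves \eqref{annuli}.

Let $h(y)=-\langle y,w\rangle$. By the choice of $z$, we have $h(y)\ge-\frac12\langle y,y\rangle$ on $E$. So the negative part of $h\kappa$ is $\mu$-integrable over $B(0,1)$. Applying $h$ to \eqref{annuli}, we see that the positive part is integrable too. Therefore, for every fixed $R$,
$$
\int_{B(0,R)}|h|\,d\mu_{0,r}=r^{-s-1}\int_{B(0,Rr)}|h|\,d\mu\le C_0R^{s+1}\int_{B(0,Rr)}|h|\kappa\,d\mu\to0
$$
as $r\to0$. Thus the limit is supported in $\ker h$. It is reflectionless by Lemma \ref{limit}.
\end{proof}

\begin{prop}\label{flatball}
If a reflectionless system exists, then $s$ is an integer. In such a system, for all $x\in E$ and $\e,a>0$, there are $z\in E\cap B(x,a)$ and $r\in(0,a)$ with $\ex(z,r)<\e$.
\end{prop}

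\begin{proof}
We use induction on the dimension $m$ of the affine hull $Y$ of $E$, which is finite by Proposition \ref{finite}. Translate so that $Y$ is a linear subspace. Recall that $E$ has Hausdorff dimension $s$. If $E=Y$, then $s=m$ and the excess vanishes identically.

Otherwise Lemma \ref{touch} produces a reflectionless system in a space of dimension $m-1$. So $s$ is an integer by the induction hypothesis, and $s\le m-1$. In particular, $E$ has empty interior in $Y$. We can therefore choose $w$ so close to $x$ that its nearest point $z_0\in E$ lies in $B(x,a)$.

By the induction hypothesis, the limit of $\mu_{z_0,1/j}$ has excess less than $\e$ at some point and some scale $r'$. By Lemma \ref{limit}(3), there is a bounded sequence $z'_j$ such that $z_0+z_j'/j\in E$ and $\ex(z_0+z'_j/j,\,r'/j)<\e$ for most $j$. Take one such $j$ that is large enough.
\end{proof}

In Sections \ref{plane} and \ref{improvement}, $s=n$ is an integer.

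\section{Two Liouville theorems on a plane}\label{plane}

\goal{We identify the reflectionless measures carried by a plane, and the solutions of moderate growth of the linear equation on that plane.}

The Fourier multipliers that occur here need not be smooth, so we use the following form of Wiener's lemma.

\begin{lem}\label{wiener}
Let $a>0$ and $v(x)=(1+|x|)^{-n-a}$ on $\R^n$. Suppose that $|f|\le Cv$, $\int|h|v\,dx<\infty$, and $f*h=0$. Then the distribution $\widehat h$ is supported in the zero set of $\widehat f$.
\end{lem}

\begin{proof}
We have $v*v\le Cv$ and $v*|h|<\infty$ everywhere, so all convolutions below are associative. After a modulation, it suffices to show that $\widehat h$ vanishes near $0$ when $\int f\,dx=1$.

Put $f_\e=\e^{-n}f(\cdot/\e)$ and $h_\e=h(\cdot/\e)$, so that $f_\e*h_\e=0$. Take a Schwartz function $\psi$ with $\widehat\psi=1$ on the unit ball, and let
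$$
g(x)=(\psi-f_\e*\psi)(x)=\int f_\e(y)(\psi(x)-\psi(x-y))\,dy\,.
$$
For $\delta<1$, the region $|y|\le\delta$ contributes at most $C\delta v(x)$. Outside it, $|f_\e|\le C(\delta)\e^av$, so the rest contributes at most $C(\delta)\e^av(x)$. Hence we can fix $\e$ so small that $|g|*v\le v/2$.

Let $u$ be a Schwartz function with $\widehat u$ supported in the unit ball. Then $u=u*g+u*f_\e$. Consequently
$$
u*h_\e=u*g*h_\e=\dots=u*g^{*k}*h_\e\to0\quad\text{as }k\to\infty\,.
$$
So $\widehat{h_\e}$ vanishes in the open unit ball.
\end{proof}

\begin{lem}\label{flatmeasure}
If the support of a reflectionless system lies in a plane, then $\mu$ is a positive multiple of Lebesgue measure on that plane.
\end{lem}

\begin{proof}
Identify the plane with $\R^n$. By Lemma \ref{touch} we have $E=\R^n$, since a space of dimension $n-1$ carries no regular measure of dimension $n$. So $\mu=\rho\,dx$, with $\rho$ and $1/\rho$ bounded.

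Convolution with the odd homogeneous kernel $K$, in the principal value sense, is bounded in $L^2(\R^n)$. Its multiplier is
$$
\widehat K(\xi)=-\frac{i\pi}2\int_{S^{n-1}}\operatorname{sgn}(\xi\cdot\omega)\,\kappa(\omega)\,\omega\,d\omega\,.
$$
Since $\kappa>0$, we have $\xi\cdot\widehat K(\xi)\ne0$ for $\xi\ne0$.

On the mean zero functions $g\in L^2(B(0,r))$, the functional
$$
\Phi(g)=\lim_{R\to\infty}\int g\,\bigl(K*(\rho\,\eta_{0,R})\bigr)\,dx
$$
is well defined and continuous. For test functions $\f$ carried by $B(0,r)$, we have $\Phi(\f\rho)=\EE(\id,\f)=0$. These products $\f\rho$ are dense, so $\Phi=0$.

If $g\in C_c^\infty(\R^n)$ has mean zero, then $|K*g|\le C(g)(1+|x|)^{-n-1}$ and $\Phi(g)=-\int(K*g)\rho\,dx$. Applying this to reflections and translates of $g$, we get $(K*g)*\rho=0$. Lemma \ref{wiener}, applied to each component and all such $g$, shows that $\widehat\rho$ is supported at the origin. Being bounded, $\rho$ is constant.
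\end{proof}

For $\f\in C_c^\infty(\R^n)$, put
$$
\Lambda_t\f(y)=\int_{\R^n}(\f(y)-\f(x))\,\kappa_t(x-y)\,dx\,.
$$
Since $\kappa$ is even, these functions converge boundedly to a function $\Lambda\f$ as $t\to0$. If $\f$ has mean zero, they are $O((1+|y|)^{-n-2})$ uniformly for $t\le1$.

\begin{lem}\label{liouville}
Suppose that $\int_{B(0,R)}h^2\,dx=O(R^{n+5/2})$ for $R\ge1$, and that $\int h\,\Lambda\f\,dx=0$ for all mean zero $\f\in C_c^\infty(\R^n)$. Then $h$ is affine.
\end{lem}

\begin{proof}
The Fourier transform of $\Lambda\f$ is $\widehat\f(\xi)\int(1-\cos(\xi\cdot x))\kappa(x)\,dx$, and the integral is positive for $\xi\ne0$. Lemma \ref{wiener} with $a=2$ shows that $h$ is a polynomial. The growth bound excludes degree $2$ and higher.
\end{proof}

\section{Improvement of flatness}\label{improvement}

\goal{We prove that a small excess of a reflectionless measure decreases when we pass to a smaller scale.}

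\begin{prop}\label{improve}
For every sufficiently small $\theta>0$, depending on $n$ and $C_0$, there is $\e_0=\e_0(\theta,n,C_0)>0$ with the following property. If a system is reflectionless, $0<\e\le\e_0$, and $\ex(x,r)\le\e$, then
$$
\ex(y,\theta r)\le\e/2\qquad\text{for all }y\in E\text{ with }|y-x|\le r\,.
$$
\end{prop}

\begin{proof}
Suppose that no $\e_0$ works for a given $\theta\in(0,1)$. After rescaling, we get reflectionless systems, numbers $\e_j\to0$, planes $L_j$, and points $y_j\in E_j$ with $|y_j|\le1$ such that $0\in E_j$ and
\begin{equation}\label{contra}
e_j(0,R,L_j)\le2\e_jR^{1/4}\quad(R\ge1)\,,\qquad\ex_j(y_j,\theta)>\e_j/2\,.
\end{equation}
Lower regularity implies that $\dist(0,L_j)\to0$. We will show that $\theta\ge c$. We pass to subsequences without further mention.

\medskip
\noindent\textbf{Step 1.} \textit{Coordinates.}
By Proposition \ref{finite}, the linear span of $E_j\cup L_j$ has dimension $m\le D+n+1$, and we may assume that $m$ does not depend on $j$. Take an Auerbach basis of the direction space of $L_j$. Complete it by norm one lifts of an Auerbach basis of the quotient. In these coordinates the span is $\R^n\times\R^{m-n}$, with points $y=(y',y'')$, and its norm is equivalent to the Euclidean norm with constants depending only on $m$. Moreover, $L_j=\{y''=b_j\}$ with $b_j\to0$.

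We may assume that the norms converge, that $\kappa_j\to\kappa$ locally uniformly away from the origin, and that $\mu_j\to\nu$ weakly. The limit is reflectionless by Lemma \ref{limit} and is supported in $\R^n\times\{0\}$ by \eqref{contra}. By Lemma \ref{flatmeasure}, $\nu$ is Lebesgue measure on this plane times a constant, which lies between $c$ and $C$.

The components of
$$
h_j(y)=(y''-b_j)/\e_j
$$
are harmonic for $\mu_j$. By \eqref{contra},
\begin{equation}\label{growth}
\int_{B(0,R)}|h_j|^2\,d\mu_j\le CR^{n+5/2}\qquad(R\ge1)\,.
\end{equation}
Since $5/2<3$, Lemma \ref{cacc} gives
\begin{equation}\label{en}
\iint_{B(0,R)\times B(0,R)}|h_j(x)-h_j(y)|^2\kappa_j(x-y)\,d\mu_j\,d\mu_j\le C(R)\,.
\end{equation}
By \eqref{growth}, we may assume that $h_j\mu_j\to h\nu$ weakly, where $h$ satisfies the same growth bound with respect to $\nu$.

\medskip
\noindent\textbf{Step 2.} \textit{The limit $h$ is affine.}
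Let $\f\in C_c^\infty(\R^n)$ have mean zero, and extend it to a function in $C_c^\infty(\R^m)$. Choose $a_j\to0$ so that $\f_j=\f-a_j\eta_{0,1}$ has mean zero with respect to $\mu_j$. Then $\EE_j(h_j,\f_j)=0$.

The Lipschitz norms of the $h_j$ are unbounded, so we need a substitute for \eqref{rate}. Replacing $\kappa_j$ by its truncation at level $t$ affects only the pairs with $|x-y|\le Ct$ in the first term of \eqref{defE}. By the Cauchy--Schwarz inequality and \eqref{en}, the change is at most $C(\f)t^{1/2}$. For large $|y|$, the bracket in \eqref{defE} is at most
$$
C(\f)\bigl(|y|^{-n-1}+|h_j(y)|\,|y|^{-n-2}\bigr)\,.
$$
By \eqref{growth}, the integral of this over $|y|\ge R$ is at most $C(\f)R^{-3/4}$. So the truncated form $\EE_{t,R}(h_j,\f_j)$ of the $j$-th system is at most $C(\f)(t^{1/2}+R^{-3/4})$ in norm, uniformly in $j$.

For fixed $t$ and $R$, the truncated form consists of integrals against $(h_j\mu_j)\times\mu_j$ of continuous functions that converge uniformly and have supports in a fixed compact set. Hence
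$$
\Bigl|\iint_{\R^n\times\R^n}\f(x)(h(x)-h(y))\kappa_t(x-y)\eta_{0,R}(y)\,dx\,dy\Bigr|\le C(\f)(t^{1/2}+R^{-3/4})\,.
$$
As $R\to\infty$, the integral tends to $\int h\,\Lambda_t\f\,dx$. Letting $t\to0$, we get $\int h\,\Lambda\f\,dx=0$. By Lemma \ref{liouville}, $h$ is affine. Its $L^2$ bound on the unit ball gives $|h(y')|\le C(1+|y'|)$.

\medskip
\noindent\textbf{Step 3.} \textit{Strong convergence.}
Put $f_j(y)=h_j(y)-h(y')$. These functions also satisfy \eqref{growth} and \eqref{en}, and $f_j\mu_j\to0$ weakly. For $\delta\in(0,1)$ and $x\in E_j$, let
$$
A_\delta f_j(x)=\int f_j\,\eta_{x,\delta}\,d\mu_j\Big/\int\eta_{x,\delta}\,d\mu_j\,.
$$
The denominators are at least $c\delta^n$, and the functions $\eta_{x,\delta}$ are equicontinuous. So for fixed $\delta$, we have $A_\delta f_j\to0$ uniformly on $E_j\cap B(0,3)$. By Jensen's inequality,
$$
|f_j(x)-A_\delta f_j(x)|^2\le C\delta\int_{B(x,2\delta)}|f_j(x)-f_j(y)|^2\kappa_j(x-y)\,d\mu_j(y)\,.
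$$
Integrate over $B(0,3)$ and use \eqref{en}. Letting first $j\to\infty$ and then $\delta\to0$, we obtain
\begin{equation}\label{strong}
\int_{B(0,3)}|f_j|^2\,d\mu_j\to0\,.
\end{equation}

\medskip
\noindent\textbf{Step 4.} \textit{The better plane.}
Let $L_j'=\{y''=b_j+\e_jh(y')\}$. Then $\dist(y,L_j')\le C\e_j|f_j(y)|$. By \eqref{strong}, $e_j(y_j,R,L_j')=o(\e_j)$ uniformly for $\theta\le R\le1$. By \eqref{growth} for $f_j$, we have $e_j(y_j,R,L_j')\le C\e_jR^{1/4}$ for $R\ge1$. Consequently,
$$
\ex_j(y_j,\theta)\le C\theta^{1/4}\e_j+o(\e_j)\,,
$$
where $C$ does not depend on $\theta$. Together with \eqref{contra}, this forces $\theta\ge c$.
\end{proof}

From now on, $\theta$ is fixed so small that the lattices of Section \ref{rare} exist and, if $s$ is an integer, Proposition \ref{improve} applies.

\section{Quiet balls}\label{back}

\goal{We transfer the last results from reflectionless measures to balls around which the oscillation is small.}

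In any system, call a pair $(x,r)$ with $x\in E$ \emph{$A$-quiet} if
$$
Ar\le\diam E\qquad\text{and}\qquad\osc(x,Ar)\le A^{-s-2}\,.
$$

\begin{lem}\label{quiet}
If $s$ is not an integer, then for all sufficiently large $A$ no system has an $A$-quiet pair. If $s$ is an integer, the following hold.
\begin{enumerate}
\item For every $\gamma>0$ there is $\e\in(0,\e_0]$ such that, for all sufficiently large $A$, every $A$-quiet pair with $\ex(x,r)\le\e$ satisfies $b\beta(x,2r)\le\gamma$.
\item Let $\e\in(0,\e_0]$. For all sufficiently large $A$, every $A$-quiet pair with $\ex(x,r)\le\e$ satisfies $\ex(y,\theta r)\le\e$ for all $y\in E\cap B(x,r)$.
\item Let $\e',a>0$. For all sufficiently large $A$ and every $A$-quiet pair $(x,r)$, there are $z\in E\cap B(x,ar)$ and $r_0\in[r/A,ar]$ with $\ex(z,r_0)\le\e'$.
\end{enumerate}
All thresholds depend only on $s$, $C_0$, and the named parameters.
\end{lem}

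\begin{proof}
If one of the statements fails, we get a sequence of counterexamples with $A_j\to\infty$. Rescale them so that $x=0$ and $r=1$. Then $\diam E_j\to\infty$, and \eqref{oscmon} gives $\osc_j(0,R)\le R^{-s-1}/A_j$ for $R\le A_j$. By Lemma \ref{limit}, the limit system is reflectionless. For non-integer $s$, this already contradicts Proposition \ref{flatball}.

(1) We can choose the counterexamples with $\ex_j(0,1)\to0$. Nearly optimal planes $L_j$ then have a limit plane $L$ with $e(0,R,L)=0$ for all $R\ge1$. So $E\subset L$, and $E=L$ by Lemma \ref{flatmeasure}. It follows that $\lim\dist(y_j,L_j)=0$ for every bounded sequence $y_j\in E_j$, and $\lim\dist(y_j,E_j)=0$ for every bounded sequence $y_j\in L_j$. Hence $\lim b\beta_j(0,2)=0$, a contradiction.

(2) By Lemma \ref{limit}(3), the limit has $\ex(0,1)\le\e$ and $\ex(y,\theta)\ge\e$ for some $y\in E$ with $|y|\le1$. This contradicts Proposition \ref{improve}.

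(3) Proposition \ref{flatball} gives $z\in E\cap B(0,a)$ and $r_0\in(0,a)$ with $\ex(z,r_0)<\e'$. Write $z$ as the limit of $z_j\in E_j$. For most $j$ we have $|z_j|<a$, $\ex_j(z_j,r_0)<\e'$, and $r_0\ge1/A_j$. This is again a contradiction.
\end{proof}

\section{Counting the cells}\label{counting}

\goal{We can now prove the theorem.}

Let $(X,\kappa,\mu)$ satisfy its assumptions. Given $A$, call $Q\in\D$ \emph{quiet} if $(z_Q,\ell(Q))$ is $A$-quiet, and \emph{noisy} otherwise. Fix $P\in\D$ with $\ell(P)\le\diam E$. Let $b_k$ be the total measure of the noisy cells $k$ generations below $P$. Only boundedly many of these generations have $A\ell(Q)>\diam E$. So Lemma \ref{carleson} and Chebyshev's inequality give
\begin{equation}\label{noisy}
\sum_{k\ge0}b_k\le C\mu(P)\,.
\end{equation}
In this section, constants may also depend on $A,q,M$, and the operator norm.

If $s$ were not an integer, then for large $A$ all cells would be noisy, by Lemma \ref{quiet}. This contradicts \eqref{noisy}. So $s=n$ is an integer.

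Given $\gamma>0$, take $\e$ from Lemma \ref{quiet}(1). Call $Q$ \emph{flat} if $\ex(z_Q,\ell(Q))\le\e$. We can choose $A=A(n,C_0,\gamma)$ and an integer $N=N(n,C_0,\gamma)$ so that
\begin{itemize}
\item[(a)] every quiet flat cell satisfies $b\beta(z_Q,2\ell(Q))\le\gamma$;
\item[(b)] all children of a quiet flat cell are flat;
\item[(c)] every quiet cell has a flat descendant at most $N$ generations below it.
\end{itemize}
Properties (a) and (b) are parts (1) and (2) of Lemma \ref{quiet}. For (c), apply part (3) with $a=\min(c_1,\theta)$. We get $z\in Q$ and $r_0\in[\ell(Q)/A,\theta\ell(Q)]$. Let $Q'$ be the cell containing $z$ with $r_0\le\ell(Q')<r_0/\theta$. It is a descendant of $Q$. By \eqref{shift}, it is flat if $\e'$ was chosen small enough in terms of $\e$, $\theta$, and $n$.

Let $a_k$ be the total measure of the non-flat cells $k$ generations below $P$. In each of these cells that is quiet, select a flat descendant as in (c). It carries at least a fixed fraction $c_2\in(0,1)$ of the measure of the cell. Let $S$ be the union of the selected cells and of the flat cells $k$ generations below $P$. Then
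$$
\mu(S)\ge\mu(P)-a_k+c_2(a_k-b_k)\,.
$$
By (b), a point of $S$ lies in a flat cell $k+N$ generations below $P$, unless it lies in a noisy cell of one of the generations $k,\dots,k+N-1$. Therefore
$$
a_{k+N}\le(1-c_2)a_k+b_k+\sum_{j=0}^{N-1}b_{k+j}\,.
$$
Sum this over $0\le k\le k_0$ and use $a_k\le\mu(P)$ for $k<N$. We obtain
$$
c_2\sum_{k=0}^{k_0}a_k\le N\mu(P)+(N+1)\sum_{k\ge0}b_k\le C\mu(P)\,.
$$
Since $k_0$ is arbitrary, (a) and \eqref{noisy} now yield
\begin{equation}\label{final}
\sum_{Q\subset P:\ b\beta(z_Q,2\ell(Q))>\gamma}\mu(Q)\le C\mu(P)\,.
\end{equation}

It remains to pass from cells to balls. Let $\gamma<\theta/4$ and $b\beta(z_Q,2\ell(Q))\le\gamma$. If $x\in Q$ and $\theta\ell(Q)<r\le\ell(Q)$, then $B(x,r)\subset B(z_Q,2\ell(Q))$, and a nearly optimal plane for the larger ball meets the smaller one. So $b\beta(x,r)\le2\gamma/\theta$. Finally, $E\cap B(x_0,r_0)$ is covered by boundedly many cells $P$ with $\theta r_0<\ell(P)\le r_0$, and the radii between $\theta r_0$ and $r_0$ contribute at most $Cr_0^n$ to \eqref{bwgl}. Thus \eqref{final} gives \eqref{bwgl} with $2\gamma/\theta$ in place of $\gamma$. The constant depends only on $\gamma,n,C_0,q,M$, and the operator norm. The theorem is proved.\qed

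\section{Failure in $c_0$}

\goal{We finish by showing that the assumption on $X$ cannot be dropped.}

Fix any $s>0$ and put $\lambda=2^{-1/s}$. Index the unit vectors $e_v$ of $c_0$ by the non-empty finite words $v$ in the letters $0$ and $1$. To an infinite word $\omega$, assign the point
$$
x(\omega)=\sum_{k\ge1}\lambda^ke_{\omega_1\dots\omega_k}\,.
$$
If $\omega$ and $\omega'$ first differ in position $k$, then $|x(\omega)-x(\omega')|=\lambda^k$. So the image $\mu$ of the fair coin measure is AD regular of dimension $s$, and its support $E$ is an ultrametric space. Three roughly equally spaced points close to a line violate the ultrametric inequality. Hence, for integer $s$, the numbers $b\beta(x,r)$ are bounded below by a positive constant at all points and scales.

Let $K$ be the Riesz kernel and let $v$ be a word of length $k$. For $x,y\in E$, the $v$-th coordinate of $x-y$ is at most $\lambda^k$ in absolute value, and it vanishes unless $|x-y|\ge\lambda^k$. So the $v$-th coordinate of $R_tf(x)$ is bounded by
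$$
\lambda^k\int_{|x-y|\ge\lambda^k}\frac{|f(y)|}{|x-y|^{s+1}}\,d\mu(y)\le C\,\mathcal Mf(x)\,,
$$
where $\mathcal M$ is the Hardy--Littlewood maximal operator of $\mu$. Taking the supremum over $v$, we get $|R_tf|\le C\mathcal Mf$ on $E$. Thus the Riesz transform is bounded from $L^2(\mu)$ to $L^2(\mu;c_0)$, and both conclusions of the theorem fail in $c_0$.

\end{document}
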